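\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ze}{\mathbb Z^2_{\rm even}}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\E}{\mathrm E}
\renewcommand{\P}{\mathrm P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\sfC}{\mathsf C}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\theta}{\vartheta}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{The critical 2D directed polymer started from a point}
\author{Claude}
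\date{Autonomous unpublished manuscript}

\begin{abstract}
In the critical window, the partition function of the 2D directed polymer started from a point tends to zero. We prove that the polymer measure nevertheless has a scaling limit, both with a free and with a pinned endpoint. The limit is a universal random probability measure on paths. It is a function of the Critical 2D Stochastic Heat Flow and is a.s.\ singular with respect to Wiener measure. We also prove a local limit theorem for the point-to-point partition function, and we show that the polymer is Brownian everywhere below the critical window. The proof is a multi-scale multiplicative decomposition, along which the normalised endpoint distribution forgets the disorder near the starting point.
\end{abstract}

\maketitle

\section{Introduction}

The directed polymer is a random walk reweighted by an i.i.d.\ space-time disorder. The basic question about it is how its paths behave for a typical realisation of the disorder. In dimensions $d\ge3$ they are Brownian at weak disorder \cite{CY06}. In $d=1$, when the disorder strength tends to zero at the right rate, the scaling limit is the continuum directed random polymer of Alberts, Khanin and Quastel \cite{AKQ14a,AKQ14b}. The corresponding regime in $d=2$ is the \emph{critical window}, where spatial averages of partition functions converge to the Critical 2D Stochastic Heat Flow (SHF) of Caravenna, Sun and Zygouras \cite{CSZ23}.

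The SHF does not by itself answer the question in $d=2$. The polymer started from a point is normalised by the point-to-plane partition function, which vanishes in the critical window \cite{CSZ17}. Accordingly, the SHF is a singular measure in the starting point \cite{CSZ25} and cannot be evaluated at a given one. The polymer measure is thus a ratio of two vanishing quantities. In this paper we show that the ratio has a limit. In the critical window:
\begin{itemize}
\item the polymer measure started from a point, free or pinned, converges to a universal random measure on paths (Theorem~\ref{th:main});
\item the point-to-point partition function, divided by the two point-to-plane partition functions, has a positive and finite limit (Theorem~\ref{th:llt});
\item the limiting polymer is a.s.\ singular with respect to Wiener measure, although its average is locally absolutely continuous (Theorem~\ref{th:prop}).
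\end{itemize}
We also show that
\begin{itemize}
\item everywhere below the window the limit is Brownian (Theorem~\ref{th:sub}).
\end{itemize}

Our starting point is the idea by which \cite{CSZ25} proves singularity. At times much shorter than the polymer length, the critical model is weakly disordered. Its partition function can therefore be written as a telescopic product over time scales, each factor being a partition function started from the endpoint distribution of the previous one. In \cite{CSZ25} this is used to study the product. We use it to study the endpoint distributions themselves, and we prove that they form a \emph{contracting} chain (Theorem~\ref{th:memory}).

We recall the model in Section~\ref{S:back} and state the main results in Section~\ref{S:res}. The two estimates behind them are presented in Sections~\ref{S:end} and~\ref{S:log}, and related work is discussed in Section~\ref{S:rel}.

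\subsection{Background on the polymer and on the SHF}\label{S:back}

Let $S$ be the simple random walk on $\Z^2$, with law $\P_x$ and kernel $q_n(z)=\P_0(S_n=z)$. Let $(\omega(n,z))$ be i.i.d.\ with law $\bbP$, mean $0$ and variance $1$, such that $\lambda(\beta):=\log\bbE[e^{\beta\omega}]$ is finite in a neighbourhood of $0$. For $\beta>0$ and a set of times $I$, put
\[
w(n,z):=e^{\beta\omega(n,z)-\lambda(\beta)},\qquad \sigma^2:=\Var(w),\qquad W_I:=\prod_{n\in I\cap\mathbb N}w(n,S_n).
\]
The length $N$ is even, and macroscopic times $tN$ are rounded to even integers. For $x,y$ in the even sublattice $\Ze$, define
\[
Z_N(x,y):=\E_x\big[W_{(0,N)}\ind_{\{S_N=y\}}\big],\qquad Z_N(x):=\sum_yZ_N(x,y),\qquad Z^*_N(y):=\sum_xZ_N(x,y).
\]
The \emph{free} and \emph{pinned} polymer measures are
\[
\bP_{N,x}(dS):=\frac{W_{(0,N)}\,\P_x(dS)}{Z_N(x)},\qquad \bP_{N,x,y}:=\bP_{N,x}(\,\cdot\,|\,S_N=y).
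\]
We regard them as laws on $C([0,1],\R^2)$ of the linearly interpolated path $X_t=S_{tN}/\sqrt N$. Without disorder, $X$ converges to the Brownian motion with kernel $g_t(x)=e^{-|x|^2/t}/(\pi t)$, whose law we call Wiener measure.

We let $\beta=\beta_N$ and measure the disorder strength by
\[
\theta_N:=\pi R_N-\frac{\pi}{\sigma^2},\qquad R_N:=\sum_{n=1}^Nq_{2n}(0)=\frac{\log N}{\pi}+O(1).
\]
The critical window is $\theta_N\to\theta\in\R$. The condition $\theta_N\to-\infty$ covers the sub-critical regime, where $\sigma^2R_N\to\hat\beta^2<1$, and the quasi-critical regime of \cite{CCR23}.

We use two results on the SHF. For $s<t$ let
\[
\sZ_{N;s,t}:=\frac2N\sum_{x,y\in\Ze}\E\big[W_{(sN,tN)}\ind_{\{S_{tN}=y\}}\,\big|\,S_{sN}=x\big]\;\delta_{x/\sqrt N}\otimes\delta_{y/\sqrt N}.
\]
If $\theta_N\to\theta\in\R$, then by \cite[Theorem~1.1]{CSZ23}
\begin{equation}\label{eq:SHF}
(\sZ_{N;s,t})_{s<t}\xrightarrow{\ d\ }(\sZ^\theta_{s,t})_{s<t}
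\end{equation}
in finite-dimensional distributions, for the vague topology on measures on $\R^2\times\R^2$. The limit is the SHF, and its law depends only on $\theta$. Our normalisation is twice that of \cite{CSZ23}, so that $\bbE[\sZ^\theta_{s,t}(dx,dy)]=g_{t-s}(y-x)\,dx\,dy$. Next, \cite[Theorem~1.1]{CSZ25} states that a.s.\ the measure $\sZ^\theta_{0,t}(dx,\R^2)$ has density zero at Lebesgue a.e.\ point. By translation invariance and uniform integrability, this gives
\begin{equation}\label{eq:sing}
\bbE\Big[\sZ^\theta_{0,t}\big(B(0,r)\times\R^2\big)^{1/2}\Big]=o(r)\qquad\text{as }r\downarrow0 .
\end{equation}

\subsection{Results for the polymer measure}\label{S:res}

Let $x_N,y_N\in\Ze$ satisfy $x_N/\sqrt N\to x$ and $y_N/\sqrt N\to y$. We write $g^x_\eps:=g_\eps(\cdot-x)$, and $\sZ^\theta_{s,t}(f,f')$ for the integral of $f\otimes f'$.

\begin{theorem}[Scaling limit of the polymer]\label{th:main}
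For $\theta\in\R$ and $x,y\in\R^2$ there are random probability measures $\bP^\theta_x$ and $\bP^\theta_{x,y}$ on $C([0,1],\R^2)$, which are measurable functions of $\sZ^\theta$, such that if $\theta_N\to\theta$ then
\[
\bP_{N,x_N}\xrightarrow{\ d\ }\bP^\theta_x,\qquad\bP_{N,x_N,y_N}\xrightarrow{\ d\ }\bP^\theta_{x,y}
\]
for the topology of weak convergence. The convergence holds jointly for finitely many starting and ending points, and jointly with \eqref{eq:SHF}. The limits do not depend on the law of $\omega$. For bounded Lipschitz $f$,
\begin{equation}\label{eq:endpoint}
\bP^\theta_x[f(X_1)]=\lim_{\eps\downarrow0}\frac{\sZ^\theta_{\eps,1}(g^x_\eps,f)}{\sZ^\theta_{\eps,1}(g^x_\eps,1)}\qquad\text{in probability.}
\end{equation}
\end{theorem}

The next result says that the divergences in $\log Z_N(x,y)$ split into one term for each endpoint. What remains converges pointwise, with no spatial averaging.

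\begin{theorem}[Local limit theorem]\label{th:llt}
If $\theta_N\to\theta\in\R$ then, jointly with the convergences in Theorem~\ref{th:main},
\[
p_N:=\frac N2\,\frac{Z_N(x_N,y_N)}{Z_N(x_N)\,Z^*_N(y_N)}\ \xrightarrow{\ d\ }\ p^\theta(x,y):=\lim_{\eps\downarrow0}\frac{\sZ^\theta_{\eps,1-\eps}(g^x_\eps,g^y_\eps)}{\sZ^\theta_{\eps,1}(g^x_\eps,1)\,\sZ^\theta_{0,1-\eps}(1,g^y_\eps)} .
\]
The limit $\eps\downarrow0$ exists in probability, and $0<p^\theta(x,y)<\infty$ a.s.
\end{theorem}

\begin{theorem}[Properties of the limit]\label{th:prop}
Let $\theta\in\R$ and let $\bP$ be $\bP^\theta_x$ or $\bP^\theta_{x,y}$.
\begin{enumerate}
\item[(a)] Fix $t\in(0,1)$, or $t=1$ in the free case. Almost surely, the law of $X_t$ under $\bP$ has no atoms and is singular with respect to Lebesgue measure. Hence $\bP$ is a.s.\ singular with respect to Wiener measure and to the Brownian bridge.
\item[(b)] For $s\in(0,\frac12)$, the law of $(X_t)_{s\le t\le1-s}$ under the averaged measure $\bbE[\bP]$ is absolutely continuous with respect to its law under Wiener measure.
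\end{enumerate}
In particular $\bP$ is not deterministic.
\end{theorem}

\begin{theorem}[Below the critical window]\label{th:sub}
If $\theta_N\to-\infty$ then, in probability, $\bP_{N,x_N}$ converges to Wiener measure started at $x$, $\bP_{N,x_N,y_N}$ converges to the Brownian bridge from $x$ to $y$, and $p_N\to g_1(y-x)$.
\end{theorem}

Thus, among sequences with $\theta_N$ bounded above, the polymer satisfies a quenched invariance principle if and only if $\theta_N\to-\infty$.

\subsection{Results for the endpoint distribution}\label{S:end}

Let $\cT$ be a deterministic set of \emph{active times}. Denote by $\bQ^\cT_n$ the polymer measure of length $n$ started from $0$ with weight $W_{\cT\cap(0,n]}$, and by $\mu^\cT_n$ the law of $S_n$ under it. We write $\mu_n$ when all times are active, and $\mu^\eps_n$ when $\cT=(\eps N,\infty)$. For a probability mass function $\mu$, define
\[
\Gamma_n(\mu):=\log\sum_{y,y'}\mu(y)\mu(y')\,G_n(y,y'),\qquad G_n(y,y'):=e^{(|y|+|y'|)/\sqrt n}\,h_n(y-y'),
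\]
where $h_n(u):=\max\{1,\sqrt n/(1+|u|)\}$. A bound on $\Gamma_n(\mu)\ge0$ says that $\mu$ lives on scale $\sqrt n$ and does not concentrate on smaller scales.

\begin{theorem}[Regularity and loss of memory]\label{th:memory}
Assume $\theta_N\le\bar\theta<\infty$.
\begin{enumerate}
\item[(a)] There is $C<\infty$ such that, for large $N$, all even $n\le N$ and all $\cT$,
\[
\bbE\big[\Gamma_n(\mu_n^\cT)\big]\le C,\qquad\bbE\Big[\log\bQ_n^\cT\big[e^{\max_{k\le n}|S_k|/\sqrt n}\big]\Big]\le C .
\]
\item[(b)] For all $0<\delta\le\tau\le1$ and $\zeta>0$,
\[
\lim_{\eps\downarrow0}\ \limsup_{N\to\infty}\ \bbP\Big(\big\|q_{\delta N}*(\mu_{\tau N}-\mu^\eps_{\tau N})\big\|_{\ell^1}>\zeta\Big)=0 .
\]
\end{enumerate}
\end{theorem}

The disorder before time $\eps N$ is what makes $Z_N(0)$ vanish. Part (b) says that it acts essentially through a scalar factor, which cancels in the polymer measure.

\subsection{A bound on the logarithmic moment}\label{S:log}

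At each scale we divide by a partition function, so we need to control its lower tail. The initial data are rough and the disorder need not be Gaussian. The following bound requires only a second moment.

\begin{theorem}[Logarithmic moment]\label{th:log}
Assume $\theta_N\le\bar\theta$. Let $n\le N$, let $\mu$ be a finitely supported probability mass function, let $\psi:\Z^2\to[0,1]$, and put $Z:=\sum_x\mu(x)\E_x[W_{\cT\cap(0,n]}\psi(S_n)]$. Suppose $m_1:=\bbE[Z]>0$. Let $m_2$ be the second moment of $Z$ when the weights have variance $\sigma_+^2:=\sigma^2+\beta^4$ in place of $\sigma^2$. Then for large $N$, uniformly in $n,\mu,\psi,\cT$,
\[
\bbE\Big[\log\frac Z{m_1}\Big]\ge-\log\frac{m_2}{m_1^2}-C\beta^3\log\frac1{m_1}-C\beta .
\]
\end{theorem}

\subsection{Related results and open questions}\label{S:rel}

For $\hat\beta<1$, the invariance principle and the local limit theorem were proved by Gabriel \cite{G23}; see also \cite{NN23}, and \cite{S95,V06} for local limit theorems in $d\ge3$. In that regime $Z_N(x)$ is bounded in $L^2$. Theorem~\ref{th:sub} extends these results to the whole region where the second moment diverges below the window.

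In the window, Clark and Mian \cite{CM24} built from the SHF an unnormalised random measure on paths whose starting point is spread over $\R^2$; see also \cite{CT25}. Disintegrating it gives a polymer for $\sZ^\theta_{0,1}(dx,\R^2)$-a.e.\ $x$. These points form a random set of Lebesgue measure zero, so nothing follows for a fixed $x$. The \emph{size} of partition functions started from small balls is studied in \cite{GT26,BTZ26,LX26}. For Gaussian disorder, the centred logarithm of the partition function was recently shown to converge as a random distribution \cite{KPZ26}. To our knowledge, no scaling limit of the polymer measure started from a point was known in the window.

Besides the decomposition, we take from \cite{CSZ25} the device of switching off the disorder in time strips, which also appears in \cite{DG22}. In \cite{CSZ25} strips are removed at every scale, at a small cost in $L^2$. We cannot do this near the starting point, where the second moment diverges, and we use Theorem~\ref{th:memory}(a) instead. The idea of propagating an energy bound for the endpoint distribution is due to Berger and Nakajima \cite{BN26}, who do so at a fixed scale. For Gaussian disorder, Theorem~\ref{th:log} follows from a convexity theorem of \cite{AC15,C23}, which was applied to polymers by Liu and Xie \cite{LX26}. We add a Lindeberg comparison to reach general disorder.

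We do not treat $\theta_N\to+\infty$, and we do not study the law of $p^\theta(x,y)$. Whether $x\mapsto\bP^\theta_x$ has a continuous version is also left open.

\section{Basic tools}

From now on $\theta_N\le\bar\theta$ and $N$ is large. Then $\beta\to0$, $\sigma\sim\beta$ and
\begin{equation}\label{eq:logN}
\log N\le\tfrac72\,\beta^{-2}.
\end{equation}
Constants $c,C$ depend only on $\bar\theta$, on the law of $\omega$ and on $\sup_N|x_N-y_N|/\sqrt N$. Any other dependence is shown by subscripts.

\subsection{Partition functions}

For a finitely supported, possibly signed, function $\varphi$, put
\[
Z_j(\varphi,y):=\sum_x\varphi(x)\,\E_x\big[W_{\cT\cap(0,j]}\ind_{\{S_j=y\}}\big],\qquad Z_j(\varphi,1):=\sum_yZ_j(\varphi,y).
\]
All estimates are uniform in $\cT$, which we omit from the notation. We apply them also after time shifts and time reversal. \emph{Switching off} a set of times means removing it from $\cT$, which is the same as averaging over the corresponding weights.

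\subsection{Random walk}

The coordinates $S^{(1)}\pm S^{(2)}$ are independent simple random walks on $\Z$; we call them the \emph{rotated coordinates}. We use the local limit theorem and the standard bounds \cite{LL10}
\begin{equation}\label{eq:rw}
q_s(z)\le\frac Cs\,e^{-c|z|^2/s},\qquad|q_s(z-x)-q_s(z)|\le\frac{C|x|}{s^{3/2}}\quad(x\in\Ze),
\end{equation}
as well as $\E_0[e^{A\max_{k\le2m}|S_k|/\sqrt m}]\le C_A$. Let $R_j(u):=\sum_{s=1}^jq_{2s}(u)$. For all $j,n\ge1$ and $\gamma\in(0,1]$,
\begin{equation}\label{eq:R}
R_j(u)\le C\log\Big(1+\frac j{1+|u|^2}\Big)\le C_\gamma\Big(\frac jn\Big)^{\gamma/2}h_n(u)^\gamma .
\end{equation}
Moreover $h_m\le\sqrt{m/n}\,h_n$ for $m\ge n$, and $\sum_{|u|\le\sqrt n}h_n(u)^a\le C_an$ for $a<2$.

\subsection{Energies}

For $A\ge0$ define
\[
\cE^A_m(\varphi):=\sum_{s=1}^m\sum_ze^{A|z|/\sqrt m}\,(q_s*\varphi)(z)^2,\qquad\cE_m:=\cE^0_m,\qquad\|\varphi\|_m:=\sqrt{\cE^1_m(\varphi)} .
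\]
The quadratic form $\cE^A_m$ has a non-negative kernel $k^A_m$, with $k^0_m(y,y')=R_m(y-y')$. Write $|z|\le\frac12(|y|+|y'|+|z-y|+|z-y'|)$ and absorb the last two terms in the Gaussian bound \eqref{eq:rw}. This gives
\begin{equation}\label{eq:k}
k^A_m(y,y')\le C_A\,e^{A(|y|+|y'|)/(2\sqrt m)}\log\Big(1+\frac m{1+|y-y'|^2}\Big).
\end{equation}
In particular $k^1_m\le CG_m$. By \eqref{eq:R} and Jensen's inequality, every probability mass function $\mu$ satisfies
\begin{gather}
\|\mu\|_m^2\le Ce^{\Gamma_m(\mu)},\qquad\cE_j(\mu)\le C(j/n)^{1/4}e^{\Gamma_n(\mu)/2},\label{eq:E1}\\
\cE^6_m(\mu)\le CK^{1/8}e^{\Gamma_n(\mu)/4}\qquad\text{if }K:=m/n\ge144 .\label{eq:E2}
\end{gather}

\subsection{Polynomial chaos and second moments}

Write $w=1+\sigma\xi$, where the $\xi$ are i.i.d.\ with mean $0$ and variance $1$. Expanding the product $W$ expresses a partition function as an orthogonal sum of monomials in the $\xi$. If the boundary data are non-negative and we insert a path functional with $|F|\le1$, each coefficient can only decrease in absolute value.

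Let $U(0,z):=\ind_{\{z=0\}}$ and, for $i\ge1$,
\[
U(i,z):=\sum_{k\ge1}\sigma_+^{2k}\sum_{\substack{0=n_0<\dots<n_k=i\\ z_0=0,\ z_1,\dots,z_k=z}}\ \prod_{l=1}^kq_{n_l-n_{l-1}}(z_l-z_{l-1})^2 .
\]
Put $U(i):=\sum_zU(i,z)$ and $\eta_m:=\sigma_+^2\sum_{i\le m}U(i)$. Let $\sfC^\varphi_j(y,y'):=\Cov(Z_j(\varphi,y),Z_j(\varphi,y'))$. Decomposing according to the first and last point of a monomial, we obtain
\begin{equation}\label{eq:cov}
0\le\sfC^\varphi_j(y,y')\le\sum_{1\le s\le t\le j}\sum_{z,z'}(q_s*\varphi)(z)^2\,\sigma_+^2U(t-s,z'-z)\,q_{j-t}(y-z')\,q_{j-t}(y'-z') .
\end{equation}
Note that the covariance is non-negative even for signed $\varphi$. The same expansion gives
\begin{equation}\label{eq:var}
\Var Z_j(\varphi,1)\le\eta_j\cE_j(\varphi),\qquad\bbE[Z_j(\delta_z,1)Z_j(\delta_{z'},1)]\le1+\eta_jR_j(z-z').
\end{equation}
Since $U$ is defined with $\sigma_+$, these bounds and the following ones also hold for weights of variance $\sigma_+^2$. The next result is proved in Appendix~\ref{A}.

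\begin{proposition}[Second moment bounds]\label{pr:2}
We have $\eta_N\le C$ and $\lim_{\tau\downarrow0}\limsup_N\eta_{\tau N}=0$. If $\theta_N\to-\infty$ then $\eta_N\to0$. For $j\le m\le N$, signed $\varphi$ and probability mass functions $\mu$,
\begin{align}
\sum_y\sfC^\varphi_j(y,y+u)&\le C\eta_j\,\cE_j(\varphi)\,\frac{1+R_j(u)}j,\label{eq:a}\\
\sum_{y,y'}\sfC^\varphi_j(y,y')\,h_j(y-y')^{3/2}&\le C\eta_j\,\cE_j(\varphi),\label{eq:b}\\
\sum_{y,y'}\sfC^\varphi_j(y,y')\,G_m(y,y')&\le C\eta_m\,\cE^6_m(\varphi)\qquad\text{if }j\ge m/2,\label{eq:c}\\
\bbE[Z_j(\mu,y)Z_j(\mu,y')]&\le C\big(1+\cE_j(\mu)\big)\frac{1+R_j(y-y')}{j^2}.\label{eq:d}
\end{align}
\end{proposition}

\section{Proofs for the polymer measure}\label{S:proofs}

In this section we deduce Theorems~\ref{th:main}--\ref{th:sub} from Theorems~\ref{th:memory} and~\ref{th:log}, which are proved in Sections~\ref{S:memproof} and~\ref{S:logproof}. We write $\bP_N$ for either the free or the pinned polymer.

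\subsection{Factoring out the endpoints}

Fix $\tau\in(0,\frac18)$ and let $n=\tau N$. Let $\mu$ be the endpoint distribution at time $n$ of the polymer started from $x_N$, with weights in $(0,n]$. Let $\nu$ be the analogous distribution for the reversed polymer started from $(N,y_N)$, with weights in $[N-n,N)$. Set
\[
\begin{array}{llll}
\text{free case:}&n'=N,&n''=N,&\psi\equiv1;\\
\text{pinned case:}&n'=N-n,&n''=N-2n,&\psi=N\nu .
\end{array}
\]
For a functional $F$ of the path during $[n,n']$, define
\[
M(F):=\sum_z\mu(z)\,\E\big[W_{(n,n')}\,F\,\psi(S_{n'})\,\big|\,S_n=z\big].
\]
The partition functions of the end pieces cancel by the Markov property, so that
\begin{equation}\label{eq:ratio}
\bP_N[F]=\frac{M(F)}{M(1)},\qquad p_N=\frac{M^{\rm pin}(1)}{2\,M^{\rm free}(1)\,M^{\rm free,*}(1)} .
\end{equation}
Here $M^{\rm free,*}$ is the time-reversed free quantity, started from $\nu$.

We call the data $(\mu,\nu)$ \emph{$L$-regular} if $\Gamma_n(\mu(x_N+\cdot))\le L$ and $\Gamma_n(\nu(y_N+\cdot))\le L$. By Theorem~\ref{th:memory}(a) this fails with probability at most $C/L$, whichever times are active. The data used in $M$ are independent of the weights in $(n,n')$, so we may condition on them.

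\begin{lemma}\label{le:mid}
Fix $L$-regular data and any set of active times in $(n,n')$. The following hold for large $N$.
\begin{enumerate}
\item[(a)] $\bbE[M(1)]\le C$ and $\bbE[(\log M(1))_-]\le C_L\log\frac1\tau$.
\item[(b)] Let $\delta\le\tau$ and $|F|\le1$. Switching off at most $\delta N$ consecutive times changes $M(F)$ by at most $C_{L,\tau}\,\delta^{1/16}$ in $L^2$.
\item[(c)] If $F\ge0$ depends only on the path during $[2n,n'']$, then
\[
\bbE[M(F)]\le C_\tau\sum_z(q_n*\mu)(z)\,\E[F\,|\,S_{2n}=z].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (c) and the first bound in (a) follow from $q_s\le C/s$. For the other claims, let $b_k(z):=\E[W_{(k,n')}\psi(S_{n'})\,|\,S_k=z]$. Then
\begin{equation}\label{eq:bb}
\bbE[b_k(z)b_k(z')]\le C_L\,\tau^{-3}\,h_N(z-z')^{1/4}\qquad\text{for }n\le k\le n''.
\end{equation}
In the free case this follows from \eqref{eq:var} and \eqref{eq:R}. In the pinned case it follows from \eqref{eq:d} applied backwards in time, with $j=n'-k\ge n$, together with \eqref{eq:E1}.

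(a) Taking $k=n$ in \eqref{eq:bb} gives $\bbE[M(1)^2]\le C_L\tau^{-4}$, also for weights of variance $\sigma_+^2$. By regularity, $\mu$ puts mass at least $\frac12$ within distance $(L+1)\sqrt n$ of $x_N$, and likewise $\nu$ around $y_N$. Hence $\bbE[M(1)]\ge c_L$ by the local limit theorem. Now apply Theorem~\ref{th:log}. In the pinned case we apply it to $M(1)/N$, whose terminal function is $\nu\le1$, and we note that $\beta^3\log N\to0$ by \eqref{eq:logN}. Since $\bbE[(\log M(1))_+]\le C$, the claim follows.

(b) The change is the sum of the monomials that have a point in the strip. Its $L^2$ norm increases if we replace $F$ by $1$, activate all times and enlarge the strip. So let the strip be $(a,a+j]$ with $j=\delta N$. By reversing time in the pinned case if necessary, we may assume $a+j\le n''$.

Let $f(y)$ be the partition function from $\mu$ at time $n$ to $y$ at time $a$. Conditioning on the weights outside the strip, the squared norm is at most
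\[
\sum_{y,y'}\bbE\big[\sfC^f_j(y,y')\big]\,\bbE[b_{a+j}(y)b_{a+j}(y')]\le C_{L,\tau}\,\delta^{-1/8}\,\bbE[\cE_j(f)].
\]
Here we used \eqref{eq:bb}, the bound $h_N\le\delta^{-1/2}h_j$, and \eqref{eq:b}. Let $i=a-n$. Since convolution with $q_i$ contracts $\ell^2$, relations \eqref{eq:R}, \eqref{eq:b} and \eqref{eq:E1} give
\begin{align*}
\bbE[\cE_j(f)]&=\cE_j(q_i*\mu)+\sum_{y,y'}\sfC^\mu_i(y,y')R_j(y-y')\\
&\le\cE_j(\mu)+C(j/i)^{1/4}\cE_i(\mu)\le C_L(j/n)^{1/4},
\end{align*}
where the second term is absent if $i=0$. The squared norm is therefore at most $C_{L,\tau}\delta^{1/8}$.
\end{proof}

\subsection{Tightness}\label{S:tight}

We show that the averaged laws $\bbE[\bP_N]$ are tight on $C([0,1],\R^2)$. This implies tightness of the random measures $\bP_N$.

We first consider the beginning of the path. Let $A:=\{\max_{k\le n}|S_k-x_N|>\rho\sqrt N\}$. Then $\bP_N(A)=M_A/M(1)$, where $M_A$ is defined like $M(1)$ but with $\mu$ restricted to the paths in $A$. Given the data, the mean of $M_A$ is at most $C$ times the probability of $A$ under the polymer of length $n$.

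Fix $\kappa>0$. By Theorem~\ref{th:memory}(a), Lemma~\ref{le:mid}(a) and Markov's inequality, with probability at least $1-\kappa$ we have
\[
M_A\le C_\kappa\,e^{-\rho/\sqrt{2\tau}}\qquad\text{and}\qquad M(1)\ge\tau^{C_\kappa},
\]
with $C_\kappa$ independent of $\tau$. Hence $\lim_{\tau\downarrow0}\limsup_N\bbE[\bP_N(A)]=0$. In the pinned case, the end of the path is treated by time reversal.

Now fix $\tau$, and let $F\in[0,1]$ depend only on the path during $[2n,n'']$. Splitting according to whether the data are $L$-regular and whether $M(1)\ge1/\Lambda$, Lemma~\ref{le:mid} gives
\begin{equation}\label{eq:dom}
\bbE\big[\bP_N[F]\big]\le\frac CL+\frac{C_L\log\frac1\tau}{\log\Lambda}+\Lambda\,C_\tau\sum_z\bbE[(q_n*\mu)(z)]\,\E[F\,|\,S_{2n}=z].
\end{equation}
If $F$ depends only on the increments, the last sum equals $\E[F]$. The modulus of continuity on $[2n,n'']$ is therefore controlled by that of the simple random walk. Together with the previous estimate, applied with $2\tau$, this proves tightness.

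\subsection{Convergence}

Let $F=f(X_{t_1},\dots,X_{t_k})$ with $0<t_1<\dots<t_k<1$, where $f$ is Lipschitz and $|f|\le1$. In the free case we allow $F$ to depend on $X_1$ as well.

Let $\bP^\eps_N$ be the polymer with the times $(0,\eps N]$ switched off and, in the pinned case, also the times $[N-\eps N,N)$. Define $p^\eps_N$ by switching off both strips in $Z_N(x_N,y_N)$, the first in $Z_N(x_N)$ and the second in $Z^*_N(y_N)$.

\begin{lemma}\label{le:cut}
As $N\to\infty$ and then $\eps\downarrow0$, we have $\bP_N[F]-\bP^\eps_N[F]\to0$ and $p_N-p_N^\eps\to0$ in probability. Moreover $\log p_N$ is tight.
\end{lemma}

\begin{proof}
Fix $\tau$ with $2\tau<\min\{t_1,1-t_k\}$, and let $\eps<\tau$. Then \eqref{eq:ratio} also holds for $\bP^\eps_N$ and $p^\eps_N$, with new data $(\mu^\eps,\nu^\eps)$ and the same weights in $(n,n')$. Call the resulting quantity $M^\eps(F)$. By Lemma~\ref{le:mid}(a), $\log M(1)$ and $\log M^\eps(1)$ are tight, uniformly in $\eps$. So it suffices to show that $M(F)-M^\eps(F)\to0$ in probability.

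Outside an event of probability $C/L$, both pairs of data are $L$-regular. Switch off the first $\delta N$ times of $(n,n')$ and, in the pinned case, the last $\delta N$ as well. By Lemma~\ref{le:mid}(b), this changes $M(F)$ and $M^\eps(F)$ by at most $C_{L,\tau}\delta^{1/16}$ in conditional $L^2$ norm.

The data now enter only through their convolutions with $q_{\delta N}$. Since $Nq_s\le C$ for $s\ge N/2$, the difference of the two modified quantities has conditional $L^1$ norm at most
\[
C\,\|q_{\delta N}*(\mu-\mu^\eps)\|_{\ell^1}+C\,\|q_{\delta N}*(\nu-\nu^\eps)\|_{\ell^1}.
\]
This tends to zero in probability by Theorem~\ref{th:memory}(b). We conclude by letting $\delta\downarrow0$ and then $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:llt}]
Write $Y_N\rightsquigarrow Y$ if $Y_N$ converges in law, jointly with \eqref{eq:SHF}, to a measurable function $Y$ of the SHF. Finitely many such convergences automatically hold jointly. We use the following form of \cite[Theorem~3.2]{B99}.
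\begin{itemize}
\item[$(\ast)$] Suppose $Y^r_N\rightsquigarrow Y^r$ for each $r$, and $Y_N-Y^r_N\to0$ in probability as $N\to\infty$ and then $r\downarrow0$. Then $Y^r$ is Cauchy in probability, and $Y_N\rightsquigarrow\lim_rY^r$.
\end{itemize}

Fix a small $\eps$. The numerator of $\bP^\eps_N[F]$ is $M(F)$ with $\tau=\eps$ and with the deterministic data $q_{\eps N}(\cdot-x_N)$ and $q_{\eps N}(\cdot-y_N)$. These data are $L$-regular for a universal $L$.

Switch off the times within $\delta N$ of each $t_iN$. The active times then form $k+1$ intervals $(a_iN,a_i'N)$, and the modified quantity equals
\[
\int\Psi_N\,d\big(\sZ_{N;a_0,a_0'}\otimes\dots\otimes\sZ_{N;a_k,a_k'}\big).
\]
The function $\Psi_N$ is built from $f$ and from the rescaled random walk kernels across the gaps. By the local limit theorem, it converges locally uniformly to a continuous function. The contribution from outside a large compact set is small in $L^1$, because its mean is bounded by a constant times the probability that the walk, or its bridge, leaves a large ball. By \eqref{eq:SHF}, the modified quantity therefore converges in the sense of $\rightsquigarrow$.

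By Lemma~\ref{le:mid}(b) and $(\ast)$ with $r=\delta$, so does $M(F)$. For $F=1$ no strips are needed. The limit is then $\sZ^\theta_{\eps,1}(g^x_\eps,1)$ in the free case and $2\sZ^\theta_{\eps,1-\eps}(g^x_\eps,g^y_\eps)$ in the pinned case, and it is a.s.\ positive by Lemma~\ref{le:mid}(a). Thus $\bP^\eps_N[F]$ and $p^\eps_N$ converge in the sense of $\rightsquigarrow$.

Lemma~\ref{le:cut} and $(\ast)$ with $r=\eps$ now show that $\bP_N[F]$ and $p_N$ converge in the same sense. The limits are given by formulas that involve only $\sZ^\theta$, $x$, $y$ and $F$. This proves Theorem~\ref{th:llt}, where positivity and finiteness come from the tightness of $\log p_N$.

Finally, a countable family of functionals $F$ of the above form separates probability measures on $C([0,1],\R^2)$. By Section~\ref{S:tight}, the sequence $\bP_N$ has subsequential limits jointly with \eqref{eq:SHF}. Each of them integrates every $F$ of the family to the function of the SHF just found. So they all coincide with one measurable function of the SHF. The case $F=f(X_1)$ gives \eqref{eq:endpoint}.
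\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sub}]
For fixed $\eps$, consider $M(F)$ with the same deterministic data. Since $\psi\le C_\eps$, relation \eqref{eq:var} gives $\Var M(F)\le C_\eps\eta_N\to0$. Hence $\bP^\eps_N[F]$ and $p^\eps_N$ are asymptotically equal to their values without disorder, which converge to the stated limits. We conclude by Lemma~\ref{le:cut} and tightness.
\end{proof}

\subsection{Properties of the limit}

\begin{proof}[Proof of Theorem~\ref{th:prop}]
(a) Let $k=tN$, and fix $\tau$ so small that $3n\le k\le n''$. We condition on $L$-regular data, and we recall that $1/M(1)$ is tight.

Let $D$ be a disc of radius $r$. By Jensen's inequality, $\bbE[M(\ind_{\{X_t\in D\}})^{1/2}]$ increases if we switch off all times outside $(k-n,k)$. After this operation, since $q_{k-2n}*\mu\le C_\tau/N$ and $q_{n'-k}*\psi\le C_\tau$, we have
\[
M(\ind_{\{X_t\in D\}})\le\frac{C_\tau}N\sum_z\sum_{z'\in\sqrt ND}\E\big[W_{(k-n,k)}\ind_{\{S_k=z'\}}\,\big|\,S_{k-n}=z\big].
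\]
By time reversal and \eqref{eq:SHF}, the right-hand side converges in law to a constant times $\sZ^\theta_{0,\tau}(D\times\R^2)$, and it is bounded in $L^1$. So \eqref{eq:sing} gives
\[
\limsup_{N\to\infty}\bbE\big[M(\ind_{\{X_t\in D\}})^{1/2}\big]=o(r),
\]
uniformly in the centre of $D$.

Tile a fixed bounded region by $O(r^{-2})$ squares $Q$ of side $r$. Choose continuous functions with $\ind_Q\le f_Q\le\ind_{D_Q}$, where $D_Q$ is the concentric disc of radius $r$. Summing the last estimate over $Q$ and passing to the limit $N\to\infty$, we find that
\[
H_r:=\sum_Qr\,\bP[f_Q(X_t)]^{1/2}\longrightarrow0\qquad\text{in probability as }r\downarrow0 .
\]
Let $\varrho$ be the density of the absolutely continuous part of the law of $X_t$. By Cauchy--Schwarz, the integral of $\sqrt\varrho$ over the region is at most $H_r$. Hence $\varrho=0$ a.e.

To exclude atoms, let $f(y)$ be the partition function from $\mu$ at time $n$ to $y$ at time $k$. The polymer probability of $\{S_k=y\}$ is $f(y)b_k(y)/M(1)$. By \eqref{eq:a} and \eqref{eq:bb}, for large $N$,
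\[
\sum_{|u|\le r\sqrt N}\sum_y\bbE\big[f(y)f(y+u)\,b_k(y)b_k(y+u)\big]\le\frac{C_{L,\tau}}N\sum_{|u|\le r\sqrt N}h_N(u)^{1/2}\le C_{L,\tau}\,r^{3/2}.
\]
Therefore $\bP^{\otimes2}(|X_t-X_t'|<r)\to0$ in probability as $r\downarrow0$.

(b) Take $\tau<\min\{s/2,\frac18\}$. Let $F\in[0,1]$ be a continuous functional of the path during $[2\tau,1-2\tau]$ that vanishes when $|X_{2\tau}-x|>R$. On the relevant range of $z$ we have $q_n*\mu(z)\le C_{\tau,R}\,q_{2n}(z-x_N)$. Let $\mathrm W$ be Wiener measure started at $x$. Passing to the limit in \eqref{eq:dom} shows that, for every $\kappa>0$,
\[
\bbE\big[\bP[F]\big]\le\kappa+C_{\kappa,\tau,R}\,\mathrm W[F].
\]
By approximation in $L^1(\bbE[\bP]+\mathrm W)$, this extends to Borel $F$ vanishing when $|X_{2\tau}-x|>R-1$. Since $\kappa$ and $R$ are arbitrary, absolute continuity follows.

A deterministic $\bP$ would equal its average, contradicting (a) and (b) at $t=\frac12$.
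\end{proof}

\section{Proof of Theorem~\ref{th:memory}}\label{S:memproof}

\subsection*{Overall strategy}

Given even times $n_0<n_1<\cdots$, the partition function from the origin is a telescopic product. Its factors are
\[
Z_{n_{i+1}-n_i}(\mu_{n_i},1),
\]
computed with the weights in $(n_i,n_{i+1}]$. The endpoint distributions form a Markov chain, with transitions
\begin{equation}\label{eq:chain}
\mu\longmapsto\mu':=\frac{Z_j(\mu,\cdot)}{Z_j(\mu,1)} .
\end{equation}
Throughout this section we consider one transition from time $n$ to time $m\le N$, with
\[
n,m\text{ even},\qquad K:=m/n\ge144,\qquad j:=m-n .
\]
The proof has three steps.
\begin{itemize}
\item In Step 1 we show that $\Gamma$ is a Lyapunov function for the chain.
\item In Step 2 we show that the difference of two endpoint distributions contracts in mean square. The heat flow gains a power of $K$, because the difference has total mass zero. The disorder contributes little, because $\eta_m$ is small for $m\ll N$.
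\item In Step 3 we multiply these estimates over the scales.
\end{itemize}

\subsection{Step 1: regularity}

Let $\mu$ be a finitely supported probability mass function and put $\Gamma:=\Gamma_n(\mu)$. By Theorem~\ref{th:log} with $\psi\equiv1$, together with \eqref{eq:var} and \eqref{eq:E2},
\begin{equation}\label{eq:cost}
-\bbE[\log Z_j(\mu,1)]\le\log\big(1+C\eta_mK^{1/8}e^{\Gamma/4}\big)+C\le\tfrac14\Gamma+C\log K .
\end{equation}
We next claim that
\begin{equation}\label{eq:num}
\sum_{y,y'}\bbE[Z_j(\mu,y)Z_j(\mu,y')]\,G_m(y,y')\le CK^{1/8}e^{\Gamma/4}.
\end{equation}
The contribution of the covariances is bounded by \eqref{eq:c} and \eqref{eq:E2}. For the product of the means we use Young's inequality,
\begin{equation}\label{eq:young}
G_m(y,y')\le e^{3(|y|+|y'|)/\sqrt m}+h_m(y-y')^{3/2}.
\end{equation}
The first term contributes at most $Ce^{\Gamma/4}$, because $3/\sqrt K\le\frac14$. The second contributes at most $C$, because $q_{2j}\le C/m$. This proves \eqref{eq:num}.

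Combining \eqref{eq:cost} and \eqref{eq:num} with Jensen's inequality, we obtain
\begin{equation}\label{eq:lyap}
\bbE[\Gamma_m(\mu')]\le\tfrac34\,\Gamma_n(\mu)+C\log K .
\end{equation}
For even $m\ge288$ take $n=2\lfloor m/288\rfloor$, so that $144\le K\le288$. For $m<288$, the quantity $\Gamma_m(\mu^\cT_m)$ is bounded deterministically. The first bound in Theorem~\ref{th:memory}(a) now follows from \eqref{eq:lyap} by induction on $m$.

For the second bound, let $\Xi_n:=\log\bQ^\cT_n[e^{\max_{k\le n}|S_k|/\sqrt n}]$. The maximum up to time $m$ is at most the maximum up to time $n$ plus the largest subsequent displacement. We condition on the weights up to time $n$ and apply Jensen's inequality twice, using $\sqrt K\ge12$. With \eqref{eq:cost} this gives
\[
\bbE[\Xi_m]\le\tfrac1{12}\,\bbE[\Xi_n]+\tfrac14\,\bbE[\Gamma_n(\mu^\cT_n)]+C,
\]
and the same induction completes the proof of part (a).

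\subsection{Step 2: contraction over one scale}

We start with two deterministic estimates. Since $(q_i*f)^2\le q_i*f^2$, convolution with $q_i$ is bounded on $\ell^2(e^{A|z|/\sqrt m})$, uniformly for $i\le2m$. Splitting $\{1,\dots,m\}$ into blocks of length $n$ then gives
\begin{equation}\label{eq:up}
\cE^6_m(\varphi)\le CK\|\varphi\|_n^2 .
\end{equation}
The same fact at scale $n$ gives $i\sum_ze^{|z|/\sqrt n}(q_i*\varphi)(z)^2\le C\|\varphi\|^2_n$ for $i\le n$. By Cauchy--Schwarz,
\begin{equation}\label{eq:l1}
\sum_ze^{|z|/(4\sqrt n)}\,|q_i*\varphi(z)|\le C\sqrt{n/i}\;\|\varphi\|_n\qquad(1\le i\le n).
\end{equation}

\begin{lemma}\label{le:contr}
If $\varphi$ is finitely supported on $\Ze$ and $\sum_z\varphi(z)=0$, then
\[
\bbE\Big[\big(\|Z_j(\varphi,\cdot)\|_m+|Z_j(\varphi,1)|\big)^2\Big]\le C\big(K^{-1/2}+K\eta_m\big)\|\varphi\|_n^2 .
\]
\end{lemma}

\begin{proof}
The variable $Z_j(\varphi,1)$ is centred, and $Z_j(\varphi,\cdot)$ has mean $q_j*\varphi$. Since $k^1_m\le CG_m$, relations \eqref{eq:c} and \eqref{eq:up} give
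\[
\bbE\big[\|Z_j(\varphi,\cdot)-q_j*\varphi\|_m^2\big]+\bbE[Z_j(\varphi,1)^2]\le C\sum_{y,y'}\sfC^\varphi_j(y,y')G_m(y,y')\le CK\eta_m\|\varphi\|_n^2 .
\]
It remains to bound $\|q_j*\varphi\|_m$. Let $f:=q_n*\varphi$, which is supported on $\Ze$ and sums to zero. For $1\le s\le m$ we have $q_{s+j}*\varphi=q_i*f$ with $i=s+m-2n\in[m/2,2m]$. By the gradient bound in \eqref{eq:rw} and by \eqref{eq:l1},
\[
\sup_z|q_i*f(z)|\le\frac C{m^{3/2}}\sum_x|x|\,|f(x)|\le\frac{C\sqrt n}{m^{3/2}}\|\varphi\|_n,\qquad\sum_ze^{|z|/\sqrt m}|q_i*f(z)|\le C\|\varphi\|_n .
\]
Multiplying these bounds and summing over $s$ gives $\|q_j*\varphi\|^2_m\le CK^{-1/2}\|\varphi\|^2_n$.
\end{proof}

Now let two probability mass functions $\mu,\tilde\mu$ on $\Ze$ evolve by \eqref{eq:chain} with the same weights, and put $\varphi:=\mu-\tilde\mu$. By linearity,
\[
\mu'-\tilde\mu'=\frac{Z_j(\varphi,\cdot)-Z_j(\varphi,1)\,\tilde\mu'}{Z_j(\mu,1)} .
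\]
Therefore
\begin{equation}\label{eq:step}
\|\mu'-\tilde\mu'\|_m\le Y\,e^{V}\,\|\mu-\tilde\mu\|_n,
\end{equation}
where
\[
Y:=\frac{\|Z_j(\varphi,\cdot)\|_m+|Z_j(\varphi,1)|}{\|\varphi\|_n},\qquad V:=\log\big(1+\|\tilde\mu'\|_m\big)+\big(\log Z_j(\mu,1)\big)_-\ge0,
\]
with $Y:=0$ if $\|\varphi\|_n=0$.

\subsection{Step 3: iteration over the scales}

We apply \eqref{eq:step} with $\mu=\mu_n$ and $\tilde\mu=\mu^\eps_n$. For $n\ge\eps N$ the two chains use the same weights. Set $d_n:=\|\mu_n-\mu^\eps_n\|_n$. By part (a) and \eqref{eq:E1}, the variables $d_n$ are tight, uniformly in $n,\eps,N$.

Suppose that $K^{3/2}\eta_m\le1$. Then there are constants $C_0,C_1$, \emph{independent of $K$}, such that
\begin{equation}\label{eq:YV}
\bbE\big[Y^2\,\big|\,\text{weights up to time }n\big]\le C_1K^{-1/2},\qquad\bbE[V]\le C_0 .
\end{equation}
The first bound is Lemma~\ref{le:contr}. The second follows from \eqref{eq:E1}, part (a), the first inequality in \eqref{eq:cost}, and $\bbE[(\log Z_j(\mu,1))_+]\le1$.

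Fix $\kappa>0$ and choose an integer $K\ge144$ such that
\[
2C_1K^{-1/2}e^{2C_0/\kappa}\le\tfrac14 .
\]
By Proposition~\ref{pr:2} we can then choose $\tau_0\le\tau/200$ with $K^{3/2}\eta_{\tau_0N}\le1$ for large $N$. Let $n_0<\dots<n_J$ be the integers of the form $2K^i$ that lie in $[\eps N,\tau_0N]$. Note that $J\ge\log_K(\tau_0/\eps)-2$.

Let $Y_i,V_i$ correspond to the transition from $n_i$ to $n_{i+1}$. By \eqref{eq:YV} and Markov's inequality, with probability at least $1-\kappa-2^{-J}$,
\[
\prod_{i<J}Y_i^2\le\big(2C_1K^{-1/2}\big)^J\qquad\text{and}\qquad\sum_{i<J}V_i\le\frac{C_0J}\kappa .
\]
On this event $d_{n_J}\le2^{-J}d_{n_0}$.

We make one last transition, from $n_J$ to $\tau N$. Its ratio lies between $144$ and a constant depending on $K$ and $\tau_0$. By Lemma~\ref{le:contr}, \eqref{eq:cost} and part (a), its factor $Ye^V$ is tight, uniformly in $\eps$ and $N$. Since $J\to\infty$ as $\eps\downarrow0$, for every $\zeta>0$
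\[
\limsup_{\eps\downarrow0}\ \limsup_{N\to\infty}\ \bbP(d_{\tau N}>\zeta)\le\kappa .
\]
As $\kappa$ is arbitrary, part (b) follows from \eqref{eq:l1} with $n=\tau N$ and $i=\delta N$.\qed

\section{The logarithmic moment bound}\label{S:logproof}

We now prove Theorem~\ref{th:log}. We interpolate between the given weights $w$ and log-normal weights $w'=e^{\beta'g-\beta'^2/2}$, where $g$ is standard Gaussian and $\beta'\sim\beta$ is chosen so that $\Var(w')=\sigma_+^2$. For $t\in[0,1]$, let each active site independently carry a copy of $w$ with probability $t$, and a copy of $w'$ otherwise. Put
\[
f(t):=\bbE_t[\log Z]\le\log m_1\le0 .
\]
Only finitely many sites are involved, so $f$ is a polynomial.

\subsection{The Gaussian case}

We use the following result \cite{C23}; see also \cite{AC15}. If $H$ is a convex function of a finite-dimensional standard Gaussian vector, with $\bbE[e^{pH}]<\infty$ for all $p>0$, then
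\[
\Phi(p):=\frac1p\log\bbE[e^{pH}],\qquad\Phi(0):=\bbE[H],
\]
is convex in $p$. At $t=0$ this applies to $H=\log Z$, which is the logarithm of a sum of exponentials of affine functions. As in \cite{LX26}, the inequality $\Phi(0)\ge2\Phi(1)-\Phi(2)$ gives
\begin{equation}\label{eq:f0}
f(0)\ge\log m_1-\tfrac12\log(m_2/m_1^2).
\end{equation}

\subsection{The derivative}

Let $\bQ$ be the polymer measure associated with $Z$. Let $u_{k,x}$ be the probability of $\{S_k=x\}$ under $\bQ$ after the weight at $(k,x)$ has been replaced by $1$. Then
\[
f'(t)=\sum_{(k,x)\text{ active}}\bbE_t\big[\log(1+u_{k,x}(w-1))-\log(1+u_{k,x}(w'-1))\big],
\]
where $w$ and $w'$ are independent of $u_{k,x}$. For $u\in[0,1]$ we have $1+u(w-1)\ge\min\{1,w\}$, and $\bbE[|w-1|^3(1+w^{-3})]\le C\beta^3$. The same holds for $w'$. A Taylor expansion therefore gives
\begin{equation}\label{eq:der}
f'(t)\ge\sum_{(k,x)\text{ active}}\bbE_t\big[\tfrac12\beta^4u_{k,x}^2-C\beta^3u_{k,x}^3\big].
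\end{equation}
We will show that the first term absorbs the second, except at times when the path moves ballistically.

\subsection{Switching off a short strip}

Let $\ell:=\lceil32\beta^{-2}\rceil$, and fix an active time $k\in[\ell,n-\ell]$. Let $\bQ^\circ$ be the polymer measure with the weights in the strip $(k-\ell,k+\ell)$ replaced by $1$. We condition on the weights outside the strip, and we write $\bbE^\circ$ for the conditional expectation.

For an event $A$ with $\bQ^\circ(A)>0$, let $D_A$ be the $\bQ^\circ(\cdot\,|A)$-average of the product of the strip weights along the path. We allow one of these weights to be replaced by $1$. Since $\beta^2\ell\le C$, Jensen's inequality gives
\[
\bbE^\circ[D_A^6]+\bbE^\circ[D_A^{-6}]\le C,\qquad-C\le\bbE^\circ[\log D_A]\le0 .
\]
Reinserting the weights multiplies the probability of $A$ by $D_A/D_\Omega$, where $\Omega$ is the whole path space. Put $v_x:=\bQ^\circ(S_k=x)$. The Cauchy--Schwarz and Jensen inequalities give
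\begin{equation}\label{eq:uv}
\bbE^\circ[u_{k,x}^3]\le Cv_x^3,\qquad\bbE^\circ[u_{k,x}^2]\ge cv_x^2,\qquad\bbE^\circ[\bQ(A)]\ge c\,\bQ^\circ(A).
\end{equation}

Let $B_k$ be the event that a rotated coordinate of $S_{k+\ell}-S_{k-\ell}$ exceeds $\ell$ in absolute value. Under $\bQ^\circ$, given $S_{k-\ell}$ and $S_{k+\ell}$, the path in the strip is a random walk bridge. Outside $B_k$, the rotated coordinates of its midpoint are independent hypergeometric variables with variance of order $\ell$, so their atoms are $O(\ell^{-1/2})$. Hence
\[
v_x\le C'/\ell+\bQ^\circ(S_k=x,\,B_k).
\]
Treating separately the sites where $v_x>2C'/\ell$, we obtain $\sum_xv_x^3\le(2C'/\ell)\sum_xv_x^2+2\bQ^\circ(B_k)$. By \eqref{eq:uv},
\[
\sum_x\bbE_t[u_{k,x}^3]\le C\beta^2\sum_x\bbE_t[u_{k,x}^2]+C\,\bbE_t[\bQ(B_k)].
\]
For the at most $2\ell$ remaining values of $k$, the same argument with the strip $\{k\}$ gives $\sum_x\bbE_t[u_{k,x}^3]\le C$. Since $C\beta^5\le\frac12\beta^4$ for large $N$, relation \eqref{eq:der} becomes
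\begin{equation}\label{eq:der2}
f'(t)\ge-C\beta^3\,\bbE_t\big[\bQ[\mathcal B]\big]-C\beta,\qquad\mathcal B:=\sum_{k=\ell}^{n-\ell}\ind_{B_k}.
\end{equation}

\subsection{Conclusion}

By Jensen's inequality, applied twice, and since $\psi\le1$,
\[
\tfrac1{16}\,\bbE_t\big[\bQ[\mathcal B]\big]\le\bbE_t\big[\log\bQ[e^{\mathcal B/16}]\big]\le\log\E[e^{\mathcal B/16}]-f(t).
\]
For the simple random walk, $\P(B_k)\le4e^{-\ell/4}$, and the events $B_k$ with $k$ in one residue class modulo $2\ell$ are independent. H\"older's inequality over the $2\ell$ classes gives
\[
\log\E[e^{\mathcal B/16}]\le\frac n{2\ell}\log\big(1+4e^{-\ell/8}\big)\le2Ne^{-4/\beta^2}\le2,
\]
where the last step uses \eqref{eq:logN}. Thus $f'(t)\ge C\beta^3f(t)-C\beta$ by \eqref{eq:der2}. Gronwall's lemma yields
\[
-f(1)\le e^{C\beta^3}\big(-f(0)+C\beta\big).
\]
Together with \eqref{eq:f0} and $m_2\ge m_1^2$, this proves Theorem~\ref{th:log}.\qed

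\appendix

\section{Second moment computations}\label{A}

We prove Proposition~\ref{pr:2}. Estimates of this type appear in \cite{CSZ19,CSZ23,BN26}. We give the proofs because we need signed data and uniformity in $\theta_N\le\bar\theta$.

\subsection{Bounds on $\eta$}

For large $N$ we have $\sigma_+^{-2}\ge R_N-(\theta_N+4)/\pi$. Since $\sum_{i\le m}U(i)\le\sum_{k\ge0}(\sigma_+^2R_m)^k$,
\[
\eta_m\le\Big(R_N-R_m-\frac{\theta_N+4}\pi\Big)^{-1}
\]
whenever the bracket is positive. This proves both claims of smallness.

Next, inserting the factor $e^{\Lambda(1-i/N)}\ge1$ in the sum defining $\eta_N$ gives
\[
\eta_N\le\frac{e^\Lambda}{\sigma_+^{-2}-R^{(\Lambda)}_N},\qquad R^{(\Lambda)}_N:=\sum_{s\le N}e^{-\Lambda s/N}q_{2s}(0)\le R_N-c\log\Lambda+C,
\]
provided the denominator is positive. It is at least $1$ for a large constant $\Lambda$, so $\eta_N\le C$.

\subsection{Bounds on $U$}

Writing $i$ as the sum of the increments $n_l-n_{l-1}$, we get
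\begin{equation}\label{eq:U1}
i\,U(i)=\sum_{a+s+b=i}U(a)\,\sigma_+^2\,s\,q_{2s}(0)\,U(b),\qquad\text{hence}\qquad\sigma_+^2U(i)\le\frac{C\eta_i^2}i .
\end{equation}
The probability mass function $q_s(\cdot)^2/q_{2s}(0)$ is the law of the midpoint of a bridge of length $2s$. Each of its rotated coordinates is a sum of $s$ signs drawn without replacement from a balanced urn. By \cite[Theorem~4]{H63}, its moment generating function at $\lambda$ is at most $e^{\lambda^2s/2}$. Since $U(i,\cdot)/U(i)$ is a mixture of convolutions of such laws, with total time $i$,
\begin{equation}\label{eq:U2}
\sum_zU(i,z)\,e^{A|z|/\sqrt m}\le C_AU(i)\qquad(i\le m).
\end{equation}

\subsection{Proof of \eqref{eq:a} and \eqref{eq:b}}

Let $e_s:=\|q_s*\varphi\|_{\ell^2}^2$. This sequence is non-increasing, so $e_s\le\cE_j(\varphi)/s$ for $s\le j$. By \eqref{eq:cov},
\[
\sum_y\sfC^\varphi_j(y,y+u)\le\sum_{1\le s\le t\le j}e_s\,\sigma_+^2U(t-s)\,q_{2(j-t)}(u).
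\]
One of $s$, $t-s$ and $j-t$ is at least $j/3$. In the three cases we bound, respectively,
\[
e_s\le\frac{3\cE_j(\varphi)}j,\qquad\sigma_+^2U(t-s)\le\frac{C\eta_j}j,\qquad q_{2(j-t)}(u)\le\frac Cj,
\]
where the second bound comes from \eqref{eq:U1}. Summing the two remaining factors freely gives \eqref{eq:a}.

For \eqref{eq:b}, recall that $h_j(u)=1$ when $|u|>\sqrt j$. This range is covered by \eqref{eq:var}. On the complement we use \eqref{eq:a} and $\sum_{|u|\le\sqrt j}h_j(u)^{3/2}(1+R_j(u))\le Cj$.

\subsection{Proof of \eqref{eq:c}}

We use \eqref{eq:young}. The second term there is covered by \eqref{eq:b}, since $h_m\le\sqrt2\,h_j$. For the first term we sum \eqref{eq:cov} against $e^{3(|y|+|y'|)/\sqrt m}$. The sums over $y$ and $y'$ give at most $Ce^{6|z'|/\sqrt m}$. By \eqref{eq:U2}, the sums over $z'$ and $t$ then give at most $C\eta_me^{6|z|/\sqrt m}$. What remains is at most $\cE^6_m(\varphi)$.

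\subsection{Proof of \eqref{eq:d}}

Let $S,S'$ be independent walks started from $\mu$, and let $\mathcal L$ be the number of active times in $(0,j]$ at which they meet. Then
\[
\bbE[Z_j(\mu,y)Z_j(\mu,y')]=\E\big[(1+\sigma^2)^{\mathcal L}\,\ind_{\{S_j=y,\,S'_j=y'\}}\big].
\]
Condition on the starting points and on the path $S'-S$, which determines $\mathcal L$. In each rotated coordinate, the two walks take a common fair step whenever their difference does not move. The numbers of such steps in the two coordinates are binomial with parameters $j$ and $\frac12$. Both are at least $j/4$, except on an event of probability at most $2e^{-j/8}$. Outside this event, the conditional probability of $\{S_j=y\}$ is at most $C/j$. Therefore, with $u=y'-y$,
\[
\bbE[Z_j(\mu,y)Z_j(\mu,y')]\le\frac Cj\sum_z\bbE[Z_j(\mu,z)Z_j(\mu,z+u)]+2(1+\sigma^2)^je^{-j/8}.
\]
The last term is $O(j^{-2})$ for small $\beta$. The sum over $z$ is at most $C/j$ plus the right-hand side of \eqref{eq:a}. This proves \eqref{eq:d}.\qed

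\end{document}
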